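\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\acts}{\curvearrowright}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\Sub}{\mathrm{Sub}}
\newcommand{\sH}{\mathrm{H}}
\newcommand{\rh}{h^{\mathrm{Rok}}}
\newcommand{\res}{\restriction}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}

\begin{document}
\title{Class-bijective maps and embeddings of Borel actions into the 2-shift}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every Borel action of a countable group $G$, free or not, admits an equivariant class-bijective Borel map to $2^G$. This answers a question of Seward and Tucker-Drob, who treated free actions. Their theorem also controls the stabilizers on the closure of the image. We show that such control is always possible with three symbols, that two suffice when $G$ is finitely generated, and that two do not suffice in general. We also determine when the map can be made injective. A free Borel action of an infinite group embeds into a free subshift of $k^G$ if and only if the supremum of the Rokhlin entropies of its ergodic invariant measures is less than $\log k$, and the analogous statement holds for aperiodic actions of finitely generated groups.
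\end{abstract}

\tableofcontents

\section{Introduction}

Throughout, $G$ is a countable group, and actions are Borel actions on standard Borel spaces. For an integer $k\ge 2$, identified with $\{0,\dots,k-1\}$, the group acts on the compact space $k^G$ by $(gu)(h)=u(g^{-1}h)$. A {\bf subshift} is a closed invariant subset of $k^G$. Given an action $G\acts X$, the equivariant Borel maps $X\to k^G$ are exactly the maps
\[
\wh\phi(x)(g)=\phi(g^{-1}x),\qquad \phi:X\to k\ \text{ Borel}.
\]
We write $f_A$ for $\wh{1_A}$. An equivariant map $f$ is {\bf class-bijective} if it is injective on each orbit, that is, if $\Stab(f(x))=\Stab(x)$ for all $x$.

Building on work of Gao, Jackson, and Seward \cite{GJS16}, Seward and Tucker-Drob \cite[Theorem 1.1]{ST16} proved that every free action of an infinite group has an equivariant Borel map $f$ to $2^G$ such that $G$ acts freely on $\ol{f(X)}$. They also showed that there are many such maps. Bernshteyn later found a short proof of existence \cite{Be23a} and extended it to certain subshifts of finite type in place of $2^G$ \cite{Be23b}. All of these results assume freeness. In \cite[\S3.3]{ST16} it is asked whether every {\bf aperiodic} action, meaning one whose orbits are all infinite, has a class-bijective equivariant Borel map to $2^G$. We show that the answer is yes, and that no hypothesis on the action is needed.

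To formulate the statement about closures, call an equivariant map $f:X\to k^G$ {\bf uniformly class-bijective} if for every $s\in G$ there is a finite $T\subseteq G$ such that
\[
sx\ne x\ \Longrightarrow\ f(x)\res T\ne f(sx)\res T .
\]
By compactness, this holds if and only if $f$ is class-bijective and the stabilizer map is continuous from $\ol{f(X)}$ to the space $\Sub(G)\subseteq 2^G$ of subgroups. For a free action it says exactly that $\ol{f(X)}$ is a free subshift.

Call an action {\bf uniformly aperiodic} if for every $n$ there is a finite $S\subseteq G$ with $|Sx|\ge n$ for all $x$. Free actions of infinite groups have this property, and so do aperiodic actions of finitely generated groups. A set $M\subseteq X$ is {\bf syndetic} if finitely many of its translates cover $X$. Finally, $\mathrm{MALG}_\mu$ denotes the measure algebra of a probability measure $\mu$, with the metric $\mu(A\triangle B)$.

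\begin{theorem}\label{thm:main}
Let $G\acts X$ be any Borel action of a countable group. Then there is a class-bijective equivariant Borel map $f:X\to 2^G$. Moreover:
\begin{enumerate}
\item There is a uniformly class-bijective equivariant Borel map $X\to 3^G$. One can replace $3^G$ by $2^G$ if $G$ is finitely generated or the action is uniformly aperiodic. For some aperiodic action of $\bigoplus_\N \Z/2\Z$ one cannot.
\item Suppose that the action is aperiodic, that $Y\subseteq X$ is a Borel set with syndetic complement, and that $\phi:Y\to2$ is Borel. Then $f$ can be chosen so that $f(y)(1_G)=\phi(y)$ for all $y\in Y$.
\item If the action in (2) is uniformly aperiodic, then there is a family $\{f_w\}_{w\in2^\N}$ of uniformly class-bijective maps as in (2) for which the sets $\ol{f_w(X)}$ are pairwise disjoint. The map $(w,x)\mapsto f_w(x)$ is Borel, and it is continuous in $w$.
\item If the action is aperiodic and $\mu$ is a quasi-invariant Borel probability measure, then the classes of Borel sets $A$ with $f_A$ class-bijective form a dense $G_\delta$ subset of $\mathrm{MALG}_\mu$.
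\end{enumerate}
\end{theorem}

For free actions of infinite groups this recovers every part of \cite[Theorem 1.1]{ST16}. The hypothesis in (3) is necessary. If it fails, then some finite index subgroup $H$ is a limit of stabilizers, so every $\ol{f(X)}$ contains one of the finitely many points of $2^G$ fixed by $H$.

Our second theorem says when these maps can be injective. The {\bf Rokhlin entropy} $\rh(\mu)$ of an ergodic invariant probability measure is the infimum of the Shannon entropies of its countable generating partitions \cite{Se19}.

\begin{theorem}\label{thm:inj}
Let $G\acts X$ be uniformly aperiodic and let $k\ge2$. The following are equivalent.
\begin{enumerate}
\item[\rm(a)] There is an injective, uniformly class-bijective, equivariant Borel map $X\to k^G$.
\item[\rm(b)] $\sup_\mu \rh(\mu)<\log k$, where $\mu$ ranges over the ergodic invariant Borel probability measures on $X$, and $\sup\varnothing=0$.
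\end{enumerate}
In particular, a free action of an infinite group has an equivariant Borel embedding into a free subshift of $k^G$ if and only if {\rm(b)} holds.
\end{theorem}

For a single measure, modulo null sets and without control of the closure, the embedding is given by Seward's finite generator theorem \cite{Se19}, which we use. When there is no invariant probability measure, the existence of an embedding into some $k^G$ is a question of Weiss \cite{We89}, \cite[Problem 5.7]{JKL02}. Tserunyan \cite{Ts15} answered it for continuous actions on $\sigma$-compact spaces. Hochman \cite{Ho19} answered it for $G=\Z$ with $k=2$, and deduced a Borel form of Krieger's theorem for $\Z$. Hochman and Seward have announced a positive answer for all countable groups in unpublished work (see \cite{Ke24,FKSV}). We have not seen their argument, and we claim no priority for Weiss's question itself. The point of Theorem \ref{thm:inj} is the exact criterion for an embedding with control of the closure.

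Applications are collected in \S\ref{sec:cons}. Theorem \ref{thm:main} is proved in \S\ref{sec:proof}, except for part (4), which is deduced from part (2) in \S\ref{sec:generic}. Theorem \ref{thm:inj} is proved in \S\ref{sec:inj}.

\section{Consequences of Theorems 1.1 and 1.2}\label{sec:cons}

\subsection{Borel structurability and chromatic number}

Let $\mathcal K$ be an isomorphism-closed class of countable relational structures. A countable Borel equivalence relation is {\bf Borel $\mathcal K$-structurable} if its classes can be equipped with structures from $\mathcal K$ in a Borel way. Such structures pull back along class-bijective Borel maps \cite[\S2.1]{ST16}, so Theorem \ref{thm:main} gives the following.

\begin{corollary}
If the orbit equivalence relation of $G\acts 2^G$ is Borel $\mathcal K$-structurable, then so is that of every Borel action of $G$. In particular, hyperfiniteness and treeability pass from $G\acts 2^G$ to all Borel actions of $G$.
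\end{corollary}

For $S\subseteq G$, let $\mathcal G_X$ be the graph on $X$ joining $x$ to $sx$ whenever $s\in S$ and $sx\ne x$. A class-bijective equivariant map is a homomorphism of these graphs. Hence $\mathcal G_{2^G}$ has the largest Borel chromatic number among all the graphs $\mathcal G_X$.

\subsection{Stabilizers in subshifts}

A {\bf uniformly recurrent subgroup} is a minimal nonempty closed conjugation-invariant subset of $\Sub(G)$. Matte Bon and Tsankov \cite{MT20} realized every closed invariant subset of $\Sub(G)$ as the set of stabilizers of an action on a compact space with continuous stabilizer map. For finitely generated groups, Elek \cite{El18} realized uniformly recurrent subgroups on spaces of finitely colored Schreier graphs, where each point records the graph as well as the coloring. We obtain realizations by subshifts.

\begin{corollary}
There is a subshift $\Sigma\subseteq3^G$ with continuous stabilizer map to which every Borel action of $G$ has a class-bijective equivariant Borel map. Every closed invariant $\mathcal Z\subseteq\Sub(G)$ is the set of stabilizers of a subshift of $\Sigma$. Every uniformly recurrent subgroup is the set of stabilizers of a minimal subshift of $2^G$ with continuous stabilizer map.
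\end{corollary}

\begin{proof}
Every action embeds into $X=(2^\N)^G$. Let $\Sigma$ be the closure of the image of $X$ under the map of Theorem \ref{thm:main}.(1). Every subgroup is a stabilizer in $X$, so $\Stab^{-1}(\mathcal Z)\cap\Sigma$ realizes $\mathcal Z$.

Now let $\mathcal Z$ be minimal. If it contains a finite index subgroup $H$, use the orbit of $1_H\in2^G$. Otherwise, by compactness of $\mathcal Z$, the action on $\{x\in X:\Stab(x)\in\mathcal Z\}$ is uniformly aperiodic. Apply Theorem \ref{thm:main}.(1) to it, and take a minimal subshift of the closure of the image. Its stabilizers form a nonempty closed invariant subset of $\mathcal Z$, which must be all of $\mathcal Z$.
\end{proof}

\subsection{Borel generators}

The next corollary extends Hochman's Borel form of Krieger's theorem to free actions of all infinite groups and to aperiodic actions of all finitely generated groups.

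\begin{corollary}
Let $G\acts X$ be uniformly aperiodic, with $\rh(\mu)<\log k$ for every ergodic invariant probability measure $\mu$. Then there is an equivariant Borel injection $X\to k^G$.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:borel} and the ergodic decomposition, $X$ splits into invariant Borel sets $X^1,X^2,\dots$, each satisfying (b) of Theorem \ref{thm:inj}. Choose the resulting embeddings $\wh{\psi_n}:X^n\to k^G$ one after another. By Remark \ref{rem:nonconst} there is a finite $V_n\subseteq G$ such that $\psi_n$ is constant on no set $V_nx$. By Remark \ref{rem:ones} we can arrange that every orbit in $X^n$ contains a point $x$ with $\psi_n=1$ on $(V_1\cup\dots\cup V_{n-1})x$. The images are then disjoint.
\end{proof}

We do not prove this corollary for aperiodic actions that are not uniformly aperiodic. Our argument does answer Weiss's question for them, but with four symbols rather than two.

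\begin{corollary}
If $G\acts X$ has no invariant probability measure, then there is an equivariant Borel injection $X\to4^G$.
\end{corollary}

\begin{proof}
The action is aperiodic, so Theorem \ref{thm:main} gives a class-bijective map $\pi$ to the set $Y$ of points of $2^G$ with infinite orbit. There is a Borel automorphism of $Y$ with infinite orbits that preserves each $G$-orbit \cite[Lemma 3.25]{JKL02}. Lift it to $X$ along $\pi$. This gives uniformly aperiodic actions of $G'=G*\Z$ on $X$ and $Y$ with the same orbits as before. Apply Proposition \ref{prop:null} to $G'$ with $R=Y$ to get $\psi:X\to2$. If $\pi(x)=\pi(x')$, then for each $g'\in G'$ there is $g\in G$ with $g'x=gx$ and $g'x'=gx'$. Hence $(\pi,\wh\psi):X\to 2^G\times2^G$ is injective.
\end{proof}

\section{Proof of Theorem 1.1}\label{sec:proof}

\subsection{Preliminary Borel combinatorics}

A {\bf window} is a finite symmetric subset of the group containing the identity. For a window $K$, a set $D\subseteq X$ is {\bf $K$-sparse} if $y\notin Kx$ for all distinct $x,y\in D$. If $D$ is $K^2$-sparse, then the sets $Kd$, $d\in D$, are disjoint, and each set $Kx$ contains at most one point of $D$. A {\bf $K$-net} of $Y$ is a Borel $K$-sparse set $D\subseteq Y$ with $Y\subseteq KD$. All choices among finitely many options below are made by taking the least one in a Borel linear order, so they are Borel.

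\begin{lemma}[\cite{KST99}]\label{lem:kst}
A Borel graph with degrees at most $m$ has a Borel proper coloring with $m+1$ colors and a Borel maximal independent set. In particular, every Borel subset of $X$ has a $K$-net for every window $K$.
\end{lemma}

\begin{lemma}\label{lem:synd}
Let $G\acts X$ be uniformly aperiodic, let $M\subseteq X$ be Borel and syndetic, and let $\epsilon>0$. Then $M$ contains infinitely many disjoint syndetic Borel sets whose union has measure at most $\epsilon$ for every invariant probability measure.
\end{lemma}

\begin{proof}
Fix a window $F$ with $X=FM$, and an integer $n\ge\max(2,1/\epsilon)$. Choose a finite $S$ with $|Sx|\ge n|F|$ for all $x$, and a window $K\supseteq FS$. Then $|Kx\cap M|\ge n$ for all $x$. For each $z$ in a $K^2$-net of $X$, list $n$ points of $Kz\cap M$, and let $M_i$ be the set of all $i$th points. The sets $M_1,\dots,M_n$ are disjoint and syndetic, and any invariant measure gives them equal measure. Now find two disjoint syndetic subsets of $M_1$ in the same way, keep one, and continue inside the other.
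\end{proof}

The next lemma takes the place of freeness. It is the existence of universal traversal sequences, due to Aleliunas, Karp, Lipton, Lov\'asz, and Rackoff \cite{AKLLR}. We include a proof in the form that we need.

\begin{lemma}\label{lem:uts}
Let $\Gamma$ be generated by a window $S$ of size $d$, and let $m\ge1$. There is $T\subseteq\Gamma$ with $|T|\le4d^2m^4+1$ such that, in every action of $\Gamma$, if $|\Gamma x|>m$ then $|Tx|>m$.
\end{lemma}

\begin{proof}
Let $x\in A\subsetneq\Gamma x$ with $|A|\le m$. Consider the random walk that applies a uniformly random element of $S$ at each step. Let $h(y)<\infty$ be its expected exit time from $A$ when started at $y$, so $h=0$ off $A$. For $y\in A$ we have $\sum_{s\in S}(h(y)-h(sy))=d$. Sum this over the set $\{h>t\}$, where $t\ge0$. The terms with $h(sy)>t$ cancel, and the others are positive, so each of the others is at most $dm$. Taking $t=h(sy)$ shows that $h(y)-h(sy)\le dm$ for all $y$ and $s$. Each point of $A$ is within $m$ steps of the complement, so $h\le dm^2$.

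Thus from any starting point the walk leaves $A$ within $2dm^2$ steps with probability at least $1/2$. It stays in $A$ for $\ell=4d^2m^4$ steps with probability at most $2^{-2dm^2}$. Whether a given sequence of steps from $x$ stays in $A$ depends only on the isomorphism type of $(A,x)$ together with the partial maps of $A$ induced by the elements of $S$. There are at most $m(m+1)^{dm}<2^{2dm^2}$ types. So a single sequence $s_1,\dots,s_\ell$ leaves $A$ in every case. Put $T=\{s_i\cdots s_1:0\le i\le\ell\}$. If $|Tx|\le m<|\Gamma x|$, then $A=Tx$ gives a contradiction.
\end{proof}

\subsection{Notation}

A {\bf coloring} is a partial function from $X$ to $k$. The points outside its domain are its {\bf holes}. For $T\subseteq G$, a coloring $\phi$ {\bf $T$-separates} $x$ and $y$ if, for some $t\in T$, the values $\phi(tx)$ and $\phi(ty)$ are defined and different. This property passes to extensions of $\phi$. A total $\phi$ gives a class-bijective map $\wh\phi$ exactly when it $G$-separates $x$ and $sx$ whenever $sx\ne x$. The map is uniformly class-bijective exactly when $G$ can be replaced here by a finite set depending only on $s$.

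\begin{remark}\label{rem:nonconst}
If the action is uniformly aperiodic and $\wh\psi$ is uniformly class-bijective, then there is a window $V$ such that $\psi$ is constant on no set $Vx$. Indeed, take a window $S$ with $|Sx|\ge2$ for all $x$, a finite $T$ that works for all $s\in S$, and $V\supseteq TS$.
\end{remark}

Fix windows $\{1_G\}=S_0\subseteq S_1\subseteq\cdots$ with union $G$, and let $G_j=\langle S_j\rangle$. We are free to choose $S_1$ as large as we like. A {\bf cell} is a finite set that is a $G_j$-orbit for some $j$, and the least such $j$ is its {\bf level}. Any two cells are nested or disjoint. A coloring {\bf resolves} a cell of level $j$ if it $G_j$-separates any two distinct points of the cell.

We will use the following observation. If $|G_jx|,|G_jy|\le N$, then the $G_j$-orbit of the pair $(x,y)$ has at most $N^2$ elements. So if $x$ and $y$ are $G_j$-separated, they are $S_j^{N^2}$-separated.

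\subsection{Outline of the construction}

As in \cite{ST16}, we color $X$ in stages. Each stage separates $x$ from $sx$ for finitely many $s$ and leaves a syndetic set of holes. The underlying count also comes from \cite{ST16}: if $Tx$ contains $m$ holes, then there are $2^m$ ways to fill them, while the number of constraints is polynomial in $|T|$. For a free action, $m$ can be taken proportional to $|T|$. For a non-free action, a ball in the group may be exponentially larger than its image in an orbit, and the count fails.

We therefore do not use balls. Lemma \ref{lem:uts} gives a single set $T$, of size polynomial in $m$, that finds $m$ holes from every starting point. To turn the count into a Borel coloring, we use Bernshteyn's device \cite{Be23a} of grouping the holes so that each constraint involves at most two groups. This handles all sufficiently big orbits of each $G_j$ (Lemma \ref{lem:step}).

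How big an orbit must be depends on $j$, which matters when $G$ is not finitely generated. So we first resolve all cells above a fixed size $L$ (Lemma \ref{lem:cells}). The cells of size less than $L$ are then the only obstacle to uniformity, and a third symbol overcomes it (\S\ref{sec:three}).

\subsection{The construction}

\begin{lemma}\label{lem:step}
Let $\Gamma\acts X$ be an action of a finitely generated group, let $M\subseteq X$ be Borel and syndetic, and let $S\subseteq\Gamma$ be finite. There are $N\in\N$, a window $W\subseteq\Gamma$, and a Borel set $M'\subseteq M$ with $M\subseteq WM'$, with the following property. Every Borel $\phi:X\setminus M\to2$ has a Borel extension to $X\setminus M'$ that $W$-separates $x$ and $sx$ whenever $s\in S$, $sx\ne x$, and $|\Gamma x|\ge N$.
\end{lemma}

\begin{proof}
Fix a window $F$ with $X=FM$, and let $m$ be an integer to be chosen below. By Lemma \ref{lem:uts} there are sets $T_1,T_0\subseteq\Gamma$, of size bounded by a polynomial in $m$, and a number $N$ such that
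\[
|T_1x|>2m|F|\quad\text{and}\quad|T_0x|>2m|F||T_1|
\]
for all $x$ in $X^*=\{x:|\Gamma x|\ge N\}$. Let $T$ be the smallest window containing $FT_1T_0$, and put
\[
\Delta=T^4ST^4,\qquad q=|\Delta|(1+|T|^2),\qquad W=T^5.
\]
Since $q$ is bounded by a polynomial in $m$, we can fix $m$ with $q2^{-m/2}<1$. Let $M'$ be a $T^2$-net of $M$.

\smallskip
\noindent\emph{Claim.} For distinct $x,y\in X^*$ there are $t_1,\dots,t_m\in T$ such that $t_ix\in M$ for all $i$, and the pairs $\{t_ix,t_iy\}$ are disjoint from each other and from $M'$.

\smallskip
Suppose that fewer than $m$ pairs have been found. Let $A$ be their union together with $M'\cap(Tx\cup Ty)$. The latter set has at most two points, so $|A|\le2m$. Choose $g_0\in T_0$ with $g_0x\notin T_1^{-1}FA$. Then choose $g_1\in T_1$ with $g_1g_0y\notin FA$, and $g_2\in F$ with $g_2g_1g_0x\in M$. The element $t=g_2g_1g_0$ satisfies $tx\in M$ and $tx,ty\notin A$. This proves the claim.

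Let $Z$ be a $T^4$-net of $X^*$, and for $z\in Z$ put $B_z=Tz\cap(M\setminus M')$. These sets are disjoint. Give color $0$ to the points of $M\setminus M'$ that lie in no $B_z$.

A \emph{task} is a pair $(z,\delta)\in Z\times\Delta$ with $\delta z\ne z$. Attach to it the $m$ pairs given by the claim for $x=z$ and $y=\delta z$. Since $Z$ is $T^4$-sparse, there is at most one $z'\in Z$ for which $Tz'$ meets $T\delta z$. We say that the task \emph{involves} $z$ and, if it exists, $z'$. Each of its pairs contains a point of $B_z$, and the other point is either already colored or in $B_{z'}$. A point $z'\in Z$ is involved in at most $q$ tasks, because such a task $(z,\delta)$ has $z=z'$ or $z\in\delta^{-1}T^2z'$.

By Lemma \ref{lem:kst}, partition $Z$ into Borel sets $Z_0,\dots,Z_q$ so that no task involves two distinct points of the same $Z_i$. In round $i$ we will color the sets $B_z$ with $z\in Z_i$. Each pair of a task becomes fully colored in the round of one of the at most two points involved. So for one of these points, at least $m/2$ of the pairs are completed in its round. Make this point responsible for the task.

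Let $z\in Z_i$, suppose that the earlier rounds are done, and color $B_z$ uniformly at random. Consider a task for which $z$ is responsible. Each of its pairs completed in this round has one point in $B_z$, and the other point is in $B_z$ or already colored. The pairs are disjoint, so they are all monochromatic with probability at most $2^{-m/2}$. Since $q2^{-m/2}<1$, some coloring of $B_z$ gives a bichromatic pair to every task for which $z$ is responsible. Choose such a coloring.

After the last round, $z$ and $\delta z$ are $T$-separated for every task $(z,\delta)$. Now let $x\in X^*$ and $s\in S$ with $sx\ne x$. Choose $g\in T^4$ with $gx\in Z$. Then $(gx,gsg^{-1})$ is a task, so $gx$ and $gsx$ are $T$-separated. Hence $x$ and $sx$ are $W$-separated.
\end{proof}

Given an integer $c\ge1$, fix an integer $L=L(c)>\max(16,4c)$ so large that
\begin{equation}\label{eq:L}
\sum_{i:\,2^{i+1}>L}4\cdot2^{-i/4}\le\frac1{4c}\qquad\text{and}\qquad ne^{-\sqrt n/(12c)}<\frac12\quad\text{for all }n\ge L.
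\end{equation}
Call a cell {\bf large} if it has at least $L$ points, and put $X_j=\{x:|G_jx|\ge L\}$. Note that $X_0=\varnothing$. A set $M$ is {\bf $j$-syndetic} if $X_j\subseteq FM$ for some finite $F\subseteq G_j$. It is {\bf $c$-dense} if it is $j$-syndetic for every $j$ and $|M\cap O|\ge|O|/c$ for every large cell $O$.

\begin{lemma}\label{lem:cells}
Let $M$ be a $c$-dense Borel set and let $\phi:X\setminus M\to2$ be Borel. There are a Borel set $R\subseteq M$, which is $j$-syndetic for every $j$, and a Borel extension of $\phi$ to $X\setminus R$ that resolves every large cell.
\end{lemma}

\begin{proof}
Put $r=4c$. Inductively let $R_j$ be an $S_j^{2r}$-net of $(M\cap X_j)\setminus S_j^{2r}\bigcup_{i<j}R_i$, and let $R=\bigcup_jR_j$. Then $M\cap X_j\subseteq S_j^{2r}R$, so $R$ is $j$-syndetic. Let $O$ be a large cell of level $i$. To each $z\in R_j\cap O$ assign the set $S_{\min(i,j)}^rz\subseteq O$. These sets are disjoint. Each has at least $r$ points, since $z\in X_{\min(i,j)}$ and $L>r$. Therefore
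\begin{equation}\label{eq:R}
|R\cap O|\le|O|/(4c).
\end{equation}

Let $O$ be a cell of level $j$ and size $n$. The group $G_j$ has fewer than $n$ orbits on ordered pairs of distinct points of $O$. Each orbit is a regular bipartite graph between two copies of $O$. By K\"onig's theorem it contains the graph of a permutation $\sigma$ of $O$, which has no fixed point. Fix one $\sigma$ for each orbit. A coloring resolves $O$ provided that for each $\sigma$ it $G_j$-separates some $z$ from $\sigma z$.

Call a large cell $O$ \emph{critical} if it has no large proper subcell $O'$ with $|O'|>|O|/2$. If such an $O'$ exists, then for each $\sigma$ there is $z$ with $z,\sigma z\in O'$, so a coloring that resolves $O'$ also resolves $O$. It therefore suffices to resolve the critical cells. Observe that the critical cells with size in a given interval $[2^i,2^{i+1})$ are pairwise disjoint.

We treat the critical cells in order of size, coloring at most $4|O|^{3/4}$ new points of $(M\setminus R)\cap O$ when we treat $O$. Suppose that we have reached $O$, with $|O|=n$. The points of $M\cap O$ colored so far were colored for critical cells inside $O$. By the observation above and (\ref{eq:L}), there are at most $n/(4c)$ of them. By (\ref{eq:R}), the set $A$ of uncolored points of $(M\setminus R)\cap O$ has size at least $n/(2c)$. So for each $\sigma$, at least $n/(4c)$ points $z\in A$ satisfy $\sigma z\notin R$. Among the corresponding pairs $\{z,\sigma z\}$ we can find at least $n/(12c)$ that are disjoint.

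Put $p=n^{-1/4}$. Independently give each point of $A$ color $0$ with probability $p$, color $1$ with probability $p$, and no color otherwise. Each of the pairs above becomes bichromatic with probability at least $p^2$. So the probability that some $\sigma$ has no bichromatic pair is at most $ne^{-\sqrt n/(12c)}<1/2$. By Markov's inequality, more than $4n^{3/4}$ points are colored with probability at most $1/2$. Hence some outcome resolves $O$ and colors few enough points.

When all critical cells have been treated, give color $0$ to the remaining points of $M\setminus R$.
\end{proof}

\begin{proposition}\label{prop:master}
Let $M$ be a $c$-dense Borel set and let $\phi:X\setminus M\to2$ be Borel. There are a Borel extension $\psi:X\to2$ of $\phi$ and finite sets $T_j\subseteq G_j$ such that, for every $j$, the coloring $\psi$ $T_j$-separates $x$ and $y$ whenever $x\in X_j$ and $x\ne y\in S_j^{2L}x$.
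\end{proposition}

\begin{proof}
Start with the coloring from Lemma \ref{lem:cells}, whose set of holes is $U_0=R$. At stage $j$, the set of holes $U_j$ will be $i$-syndetic for all $i\ge j$. Apply Lemma \ref{lem:step} to $G_j\acts X_j$, the set $U_j\cap X_j$, and the finite set $S_j^{2L}$. This gives $N$, $W$, and an extension of the coloring. The new set of holes satisfies $U_j\subseteq WU_{j+1}$ with $W\subseteq G_j$, so it is again $i$-syndetic for $i\ge j$.

Let $x\in X_j$ and $x\ne y\in S_j^{2L}x$. If $|G_jx|\ge N$, then $x$ and $y$ are now $W$-separated. Otherwise $G_jx$ is a large cell, and it is already resolved. So $T_j=W\cup S_j^{N^2}$ works. After all stages, give color $0$ to the remaining holes.
\end{proof}

\begin{proof}[Proof of the first assertion of Theorem \ref{thm:main}, of (2), and of the two-symbol cases of (1)]
Apply Proposition \ref{prop:master} with $M=X$ and $c=1$. Then recolor each $G$-orbit with fewer than $L$ points so that exactly one of its points has color $1$. Distinct points of such an orbit are $G$-separated. Every other point lies in $X_j$ for all large $j$. So $\wh\psi$ is class-bijective.

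If $G$ is finitely generated, choose $S_1$ to generate $G$. Then $X\setminus X_1$ is the union of the orbits with fewer than $L$ points, and distinct points of such an orbit are $S_1^L$-separated. If the action is uniformly aperiodic, choose $S_1$ with $X_1=X$. In both cases $\wh\psi$ is uniformly class-bijective.

For (2), let $M=X\setminus Y$, fix a window $F$ with $X=FM$, and choose $S_1\supseteq F$. A large cell $O$ has level at least $1$, so $O=F(M\cap O)$. Hence $M$ is $|F|$-dense. Apply Proposition \ref{prop:master}, and note that $X=\bigcup_jX_j$ by aperiodicity.
\end{proof}

\subsection{Three symbols}\label{sec:three}

Let $O$ be a finite transitive $G_j$-set. Call a function $O\to3$ {\bf good} if it resolves every cell contained in $O$, and let $a(O)$ be the number of good functions.

\begin{lemma}\label{lem:count}
We have $a(O)\ge\frac32\cdot2^{|O|}$.
\end{lemma}

\begin{proof}
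We use induction on $j$. For $j=0$ we have $|O|=1$ and $a(O)=3$. Let $j\ge1$, let $n=|O|$, and let $O_1,\dots,O_r$ be the $G_{j-1}$-orbits in $O$, with $O_1$ of largest size. We may assume that $r\ge2$. The number of functions that are good on every $O_i$ is $P=\prod_ia(O_i)\ge(3/2)^r2^n$.

Fix $x\in O_1$. If one of these $P$ functions is not good, then it fails to $G_j$-separate $x$ from some $y\notin O_1$. Fix such a $y$, and let $\sim$ be the smallest $G_j$-invariant equivalence relation on $O$ with $x\sim y$. A function that fails for $y$ separates no two $\sim$-related points. Since one such function is good on every $O_i$, each $\sim$-class meets each $O_i$ at most once. All classes have at least two points. So if we group the sets $O_i$ according to their images in $O/{\sim}$, then each group has at least two members. A function that fails for $y$ is determined by its restriction to one member of each group. Taking the member with least $a(O_i)$, we see that at most $\sqrt P$ functions fail for $y$. Thus
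\[
a(O)\ge\sqrt P\,\big(\sqrt P-(n-|O_1|)\big).
\]
If $r=2$, then $\sqrt P\ge\frac32\cdot2^{n/2}$ and $n-|O_1|\le\lfloor n/2\rfloor\le\frac12\cdot2^{n/2}$. If $r\ge3$, then $\sqrt P\ge1.83\cdot2^{n/2}$ and $n-|O_1|\le n-1\le2^{n/2}$, and $1.83\cdot0.83>3/2$. The bound follows in both cases.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{thm:main}.(1)]
Take $c=2$ and $L=L(2)$. On each $G$-orbit with fewer than $L$ points, choose a good function. It $S_j^{L^2}$-separates $x$ and $sx$ whenever $s\in S_j$ and $sx\ne x$. So we may assume that $X=\bigcup_jX_j$.

The \emph{height} of $x$ is the largest $h$ with $x\notin X_h$, and the \emph{block} of $x$ is $G_hx$. The blocks partition $X$, and all points of a block have the same height. Every $G_j$-orbit in $X_j$ is a union of blocks of height less than $j$.

For each $h$ and each isomorphism type of transitive $G_h$-sets of size $n<L$, fix a model $B^*$ and a subset $M^*$ of size $\lceil n/2\rceil$. The model has at most $n$ automorphisms, and $\frac32\cdot2^n/n\ge2^{\lceil n/2\rceil}$. So by Lemma \ref{lem:count} we can fix good functions $\chi_u:B^*\to3$, indexed by $u\in2^{M^*}$, no two of which differ by an automorphism. For each block $B$, choose an isomorphism $\iota_B$ from its model onto $B$.

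The set $M=\bigcup_B\iota_B(M^*)$ contains at least half of every large cell, and $X_j\subseteq S_j^LM$. So $M$ is $2$-dense. Let $\psi$ and $T_j$ be given by Proposition \ref{prop:master} for $\phi=0$. Define $\chi:X\to3$ on each block by
\[
\chi\circ\iota_B=\chi_u,\qquad\text{where }u=(\psi\circ\iota_B)\res M^*.
\]
From now on, separation refers to $\chi$. We first show:
\begin{quote}
$(\star)$ If $x$ and $y$ have the same height $h$ and are not $S_h^{L^2}$-separated, then $\psi(x)=\psi(y)$.
\end{quote}
Indeed, $x$ and $y$ are not $G_h$-separated. Since $\chi$ resolves both blocks, $gx\mapsto gy$ for $g\in G_h$ is a well-defined isomorphism between them, and it preserves $\chi$. So the blocks have the same model and the same $u$. The induced automorphism of the model preserves the good function $\chi_u$, so it is the identity. This proves $(\star)$.

Next we construct finite sets $K_j\subseteq G_j$ with the following property: if $x$ and $y$ are not $K_j$-separated, then either both lie outside $X_j$, or both lie in $X_j$ and $\psi(x)=\psi(y)$. Take $K_0=\{1_G\}$. Given $K_{j-1}$, put $K=K_{j-1}\cup S_j^{L^2}$. If $x,y\in X_j$ are not $K$-separated, then both lie in $X_{j-1}$ or both have height $j-1$. In either case $\psi(x)=\psi(y)$. By the choice of $T_j$, it follows that
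\begin{equation}\label{eq:sep}
x\in X_j\text{ and }x\ne y\in S_j^{2L}x\ \Longrightarrow\ x\text{ and }y\text{ are }KT_j\text{-separated}.
\end{equation}
Now let $x\notin X_j$ and $y\in X_j$. Since $|S_j^Ly|\ge L>|G_jx|$, there are $g,g'\in S_j^L$ with $gx=g'x$ and $gy\ne g'y$. By (\ref{eq:sep}), $gy$ and $g'y$ are $KT_j$-separated. Hence $x$ and $y$ are $KT_jS_j^L$-separated. So $K_j=K\cup KT_jS_j^L$ is as required.

Finally, let $j\ge1$, $s\in S_j$, and $sx\ne x$. If $x\in X_j$, then (\ref{eq:sep}) applies to $x$ and $sx$. Otherwise $G_jx$ is a cell inside a block, so $x$ and $sx$ are $S_j^{L^2}$-separated. Thus $\wh\chi$ is uniformly class-bijective.

\smallskip
It remains to show that two symbols do not always suffice. Let $G=\bigoplus_\N\Z/2\Z$ with basis $e_1,e_2,\dots$, and let $X$ be the disjoint union of the sets $G/H$ over all finite subgroups $H$. Suppose that $\phi:X\to2$ and finite sets $T_s$ are such that $\phi$ $T_s$-separates $x$ and $sx$ whenever $sx\ne x$. Put $a=e_1$, and choose $m\ge1$ with $T_a\subseteq\langle e_1,\dots,e_m\rangle$. Put $b=e_{m+1}$, and choose $n>m$ with $T_b\cup T_{ab}\subseteq\langle e_1,\dots,e_n\rangle$. Let
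\[
H=\langle e_i:i\le n,\ i\ne1,\ i\ne m+1\rangle,\qquad O=\{H,aH,bH,abH\}.
\]
Each element of $T_a$ acts on $O$ as $1_G$ or as $a$, so $\phi(x)\ne\phi(ax)$ for all $x\in O$. With only two colors, this forces $\phi\res O$ to be invariant under $s=b$ or under $s=ab$. But $T_s$ preserves $O$ and commutes with $s$. So $H$ and $sH$ are not $T_s$-separated, a contradiction.
\end{proof}

\subsection{Maps with disjoint closures}

The idea of recording information in the local maxima of a count of $1$'s is taken from \cite{ST16}. Without freeness, the count has to be weighted.

\begin{lemma}\label{lem:split}
Let $G\acts X$ be uniformly aperiodic and let $M\subseteq X$ be Borel and syndetic. There are a syndetic Borel set $M'\subseteq M$ and disjoint subshifts $\Sigma_0,\Sigma_1\subseteq2^G$ with the following property. For $i=0,1$, every Borel $\phi:X\setminus M\to2$ has a Borel extension $\phi^i$ to $X\setminus M'$ such that $\wh\psi(X)\subseteq\Sigma_i$ for every $\psi:X\to2$ extending $\phi^i$.
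\end{lemma}

\begin{proof}
Fix a window $F$ with $X=FM$, and put $\epsilon=1/(10|F|)$. We first find a finitely supported probability measure $\lambda$ on $G$ such that for all $x,y\in X$,
\begin{equation}\label{eq:lambda}
\lambda\{g:gx=y\}\le\epsilon\qquad\text{and}\qquad\lambda\{g:gx\in M\}\ge10\epsilon.
\end{equation}
Take a window $S$ with $|Sx|\ge2/\epsilon$ for all $x$, and an integer $n\ge2|S|/\epsilon$. Let $\lambda_0$ be the average of the convolution powers $0,\dots,n-1$ of the uniform measure on $S$. Fix $x$, and put $v(y)=\lambda_0\{g:gx=y\}$. By telescoping, $\sum_{s\in S}(v(y)-v(sy))\le|S|/n\le\epsilon/2$. At a maximum $y$ of $v$, this gives $v\ge v(y)-\epsilon/2$ on $Sy$. Since $v$ has total mass $1$, we get $v(y)\le\epsilon$. Now let $\lambda$ be the law of $g'g$, where $g'$ is uniform in $F$ and $g$ is independent with law $\lambda_0$.

For $\psi:X\to2$, put $a_\psi(x)=\sum_g\lambda(g)\psi(gx)$. The values of these functions lie in a fixed finite set, of size $q$ say. Let $T$ be a window containing the support of $\lambda$, let $M'$ be a $T^2$-net of $M$, and let $W=T^{2q+6}$. Call $y$ a \emph{peak} if $a_\psi(y)$ is the maximum of $a_\psi$ on $Wy$. The same definitions apply to $G\acts 2^G$ with the coloring $u\mapsto u(1_G)$. Let $\Sigma_i$ consist of those $u\in2^G$ such that the value $a$ at every peak in the orbit of $u$ satisfies $\lfloor a/(2\epsilon)\rfloor\equiv i\pmod2$. These sets are closed and invariant. They are disjoint because every orbit has a peak.

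Given $\phi$, fill all its holes with $0$, and let $a_0$ be the resulting function $a_\psi$. Let $Y_0$ be the set of $y$ such that $a_0(y)$ is the maximum of $a_0$ on $T^2y$. Taking nets for the values of $a_0$ in decreasing order, we get a Borel $T^4$-sparse set $D\subseteq Y_0$ such that every $y\in Y_0$ has some $d\in D\cap T^4y$ with $a_0(d)\ge a_0(y)$. From any point, at most $q$ strictly increasing $T^2$-steps lead into $Y_0$. So
\begin{equation}\label{eq:climb}
\text{every }y\in X\text{ has some }d\in D\cap T^{2q+4}y\text{ with }a_0(d)\ge a_0(y).
\end{equation}

For each $d\in D$, switch the points of $Td\cap(M\setminus M')$ to $1$ one at a time. This changes the weighted count only on $T^2d$, and these sets are disjoint. Let $p(d)$ be the maximum of the count on $T^2d$. It starts at $a_0(d)$. By (\ref{eq:lambda}) it grows by at most $\epsilon$ at each step and eventually reaches at least $a_0(d)+9\epsilon$. So we can stop at a moment when
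\[
p(d)>a_0(d)+\epsilon\qquad\text{and}\qquad\lfloor p(d)/\epsilon\rfloor\equiv2i\pmod4.
\]
Let $\phi^i$ be the resulting coloring, restricted to $X\setminus M'$.

Let $\psi$ extend $\phi^i$. Each set $Tx$ contains at most one point of $M'$, so the colors on $M'$ add at most $\epsilon$ to any count. Let $y$ be a peak, and take $d$ as in (\ref{eq:climb}). Then $T^2d\subseteq Wy$, so $a_\psi(y)\ge p(d)>a_0(y)+\epsilon$. Hence $y\in T^2d'$ for some $d'\in D$. Since $T^2d'\subseteq Wy$, we get $p(d')\le a_\psi(y)\le p(d')+\epsilon$. Thus $\lfloor a_\psi(y)/(2\epsilon)\rfloor\equiv i\pmod2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}.(3)]
As in the proof of (2), the set $X\setminus Y$ is $c$-dense for a suitable $c$, and we may enlarge $S_1$ so that $X_1=X$. Lemma \ref{lem:cells} gives an extension $\phi_\varnothing$ of $\phi$ that resolves every large cell and has a syndetic set of holes $U_0$. Enumerate $G$ as $s_0,s_1,\dots$.

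Suppose that colorings $\phi_v$, $v\in2^n$, have been defined, all with the same syndetic set of holes $U_n$. Lemma \ref{lem:split} gives extensions $\phi_v^0$ and $\phi_v^1$, all with the same set of holes $U_n'$. Choose $j\ge1$ such that $s_n\in G_j$ and $U'_n$ is $j$-syndetic. Apply Lemma \ref{lem:step} to $G_j$, $U'_n$, and $\{s_n\}$ to extend each $\phi_v^i$ to a coloring $\phi_{vi}$. These have a common syndetic set of holes $U_{n+1}$. The finite $G_j$-orbits are already resolved. So, as in Proposition \ref{prop:master}, a single finite set separates $x$ and $s_nx$ whenever $s_nx\ne x$.

For $w\in2^\N$, let $\psi_w$ be $\bigcup_n\phi_{w\res n}$, extended by $0$ on $\bigcap_nU_n$, and put $f_w=\wh{\psi_w}$. Each $f_w$ is uniformly class-bijective. If $w$ and $w'$ first differ at $n$, then the images of $f_w$ and $f_{w'}$ lie in the two disjoint subshifts of stage $n$. The map $(w,x)\mapsto f_w(x)$ is Borel. It is continuous in $w$ because, for fixed $x$, the value $\psi_w(x)$ depends on finitely many digits of $w$.
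\end{proof}

\section{Genericity of class-bijective maps}\label{sec:generic}

\begin{proof}[Proof of Theorem \ref{thm:main}.(4)]
The $G_\delta$ property is essentially in \cite[\S4]{ST16}, and here is a direct argument. For $s\in G$ and finite $T\subseteq G$, consider the measure of the set of $x$ such that $sx\ne x$ and $1_A$ does not $T$-separate $x$ and $sx$. By quasi-invariance this is a continuous function of $[A]\in\mathrm{MALG}_\mu$. So the classes $[A]$ for which its infimum over $T$ is zero for every $s$ form a $G_\delta$ set. These are the classes for which $f_A$ is class-bijective off an invariant null set. Applying the first assertion of Theorem \ref{thm:main} on that null set gives a representative for which $f_A$ is class-bijective everywhere.

For density, it suffices by part (2) to find syndetic Borel sets of arbitrarily small measure, since we can then prescribe $A$ on the complement. Fix $n$. By aperiodicity there is a window $S$ such that $X'=\{x:|Sx|\ge n\}$ has measure greater than $1-1/n$. For each $z$ in an $S^2$-net of $X'$, list $n$ points of $Sz$, and let $M_i$ be the set of all $i$th points. The sets $M_i$ are disjoint, so one of them has measure at most $1/n$. Since $X'\subseteq S^3M_i$, the set $M_i\cup(X\setminus X')$ is syndetic, and its measure is less than $2/n$.
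\end{proof}

\section{Proof of Theorem 1.2}\label{sec:inj}

We use Theorem \ref{thm:main} to write a factor $\pi:X\to Y$ on a small part of $X$, in such a way that it remains legible however the rest is colored. Locations defined in $Y$ can then be used to store data. For $R\subseteq Y$, we also write $R$ for its preimage in $X$ or in $Y\times2^G$.

\subsection{Making room}

\begin{lemma}\label{lem:room}
Let $G\acts X$ be uniformly aperiodic, let $\epsilon>0$, and let $V_0\subseteq G$ be finite. There are a uniformly aperiodic invariant Borel set $Y\subseteq2^G$, a uniformly class-bijective equivariant Borel map $\pi:X\to Y$, a syndetic Borel set $R\subseteq Y$, and a Borel coloring $\phi:X\setminus R\to2$ such that:
\begin{enumerate}
\item[\rm(i)] $\mu(R)\ge1-\epsilon$ for every invariant probability measure $\mu$ on $X$;
\item[\rm(ii)] every orbit contains a point $x$ with $\phi=1$ on $V_0x$;
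\item[\rm(iii)] there is a continuous $\Phi:k^G\to2^G$ with $\Phi\circ\wh\psi=\pi$ for every $\psi:X\to k$ extending $\phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a window $S\supseteq V_0$ with $|Sx|\ge\max(2,2/\epsilon)$ for all $x$, and put $V=S^2$. Choose a window $W$ with $|Wx|>|V^3|$ for all $x$, and put $J=V^2WV$. Choose a window $K\supseteq SJ$ with $|Kx|>\max(|SJ|,2|J|/\epsilon)$ for all $x$. Let $D$ be a $K^2$-net of $X$. For each $d\in D$ pick $m_d\in Wd\setminus V^3d$.

The set $M=\{m_d:d\in D\}$ is syndetic and disjoint from $VD$. By Theorem \ref{thm:main}.(3) there is a Borel $\psi_0:X\to2$, equal to $1$ on $VD$ and to $0$ off $VD\cup M$, such that $\pi=\wh{\psi_0}$ is uniformly class-bijective. Let $Q$ be the preimage under $\pi$ of a $V$-net of $2^G$. By class-bijectivity, $Q$ is a $V$-net of $X$. Put
\[
R=X\setminus(JD\cup Q),\qquad\phi=\psi_0\res(JD\cup Q).
\]

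Property (ii) is clear. The sets $Kd$, $d\in D$, are disjoint, and so are the sets $Sq$, $q\in Q$. Hence $\mu(JD)\le\epsilon/2$ and $\mu(Q)\le\epsilon/2$, which gives (i). Each $Kd$ contains a point $y\notin SJD$. Then $Sy$ misses $JD$ and has at least two points, at most one of which is in $Q$. So $R$ is syndetic in $X$.

For (iii), let $\psi$ extend $\phi$, and let $D'$ be the set of $x$ with $\psi=1$ on $Vx$. We claim that $VD'=VD$. Clearly $D\subseteq D'$. Let $x\in D'$, and pick $q\in Vx\cap Q$. Then $\psi_0(q)=1$, so $q\in Vd\cup\{m_d\}$ for some $d\in D$. Hence $Vx\subseteq V^2q\subseteq Jd$. On $Jd$ we have $\psi=\psi_0$, so $Vx\subseteq Vd\cup\{m_d\}$. Since $|Vx|\ge2$, the set $Vx$ meets $Vd$, and therefore $Vx\subseteq V^3d$. Thus $m_d\notin Vx$, and $Vx\subseteq Vd$. This proves the claim.

It follows that $JD'=JD$. So $\psi_0(x)=1$ if and only if $\psi(x)=1$ and $x\in JD'$. This local rule defines $\Phi$. Taking $\psi=\psi_0$ shows that $JD$, and hence $R$, is the preimage under $\pi$ of a Borel subset of $2^G$. The action on $\ol{\pi(X)}$ is uniformly aperiodic because its stabilizer map is continuous. Fix a finite $F$ with $X=FR$, and let $Y$ be the set of points of $\ol{\pi(X)}$ whose orbit is contained in $FR$.
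\end{proof}

\subsection{Actions without invariant measures}

The next proof has two steps. The first finds a factor without invariant measures. Its two cases correspond to Hochman's divergent and deficient points \cite{Ho19}, with random walk averages in place of time averages. The second step passes from such a factor to a generator, an idea due to Tserunyan \cite{Ts15}.

We use Nadkarni's theorem in the following form (see \cite[Theorem 4.3.1]{BK96} and \cite[\S2]{DJK94}). If a countable Borel equivalence relation on $Z$ has no invariant probability measure, then there are Borel injections $\theta_0,\theta_1,\dots:Z\to Z$ with disjoint ranges, each of which sends every point into its own class.

Fix a probability measure $\lambda$ on $G$ with full support. For any action, put
\[
d_n(A,x)=\frac1n\sum_{i<n}\lambda^{*i}\{g:gx\in A\},\qquad\ol d(A,x)=\limsup_nd_n(A,x).
\]
Say that $A$ is {\bf regular} at $x$ if $\lim_nd_n(gA,hx)$ exists for all $g,h\in G$ and does not depend on $g$ or $h$. The sets regular at $x$ are closed under translation and finite disjoint unions.

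Suppose that an invariant probability measure is given. By the Dunford--Schwartz ergodic theorem \cite[Theorem VIII.6.6]{DS58}, $d_n(A,\cdot)$ converges almost everywhere. The limit is the conditional expectation of $1_A$ on the invariant sets, since by strict convexity an $L^2$ function fixed by $\lambda$-averaging is $G$-invariant. So each Borel set is regular almost everywhere, and for each sequence of Borel sets we have $\ol d(\bigcup_iA_i,x)\le\sum_i\ol d(A_i,x)$ almost everywhere.

\begin{proposition}\label{prop:null}
Let $\pi:X\to Y$ be an equivariant Borel map to a uniformly aperiodic action, and let $R\subseteq Y$ be Borel and syndetic. Suppose that $X$ has no invariant probability measure. Then there is a Borel coloring $\psi:\pi^{-1}(R)\to2$ that $G$-separates all distinct $x,x'$ with $\pi(x)=\pi(x')$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:synd}, choose disjoint syndetic Borel sets $R',R_0,R_1,\ldots\subseteq R$, and windows $F_i$ with $Y=F_iR_i$. In $Y\times2^G$, put
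\[
C=\{(y,u):u(1_G)=1\},\qquad C_i=F_i(C\cap R_i)\quad(i\ge1).
\]
Let $Z$ be the saturation of the set of points $z$ such that $C\cap R_0$ is not regular at $z$ or $\ol d(\bigcup_iC_i,z)>\sum_i\ol d(C_i,z)$. By the remarks above, $Z$ is an invariant Borel set that carries no invariant probability measure.

\smallskip
\noindent\emph{Step 1.} We find a Borel set $B\subseteq X$, contained in $\bigcup_{i\ge0}R_i$, such that $\rho=(\pi,f_B)$ maps $X$ into $Z$.

By Nadkarni's theorem there are a Borel partition $X=\bigsqcup_nQ_n$ and elements $g_n,h_n\in G$ such that all the sets $g_nQ_n$ and $h_nQ_n$ are pairwise disjoint. Let $\cA$ be a countable invariant algebra of Borel subsets of $X$ containing $R_0$ and every $Q_n$, and enumerate it. We define $B$ on each orbit $Gx$ by a Borel rule that depends only on the orbit.

Suppose first that some member of $\cA$ is not regular at $x$. Every member of $\cA$ is a finite disjoint union of translates of members of $\cA$ contained in $R_0$. So some $A\in\cA$ with $A\subseteq R_0$ is not regular at $x$. Let $B$ agree on $Gx$ with the first such $A$. Then $C\cap R_0$ is not regular at $\rho(x)$, so $\rho(x)\in Z$.

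Otherwise, $m(A)=\lim_nd_n(A,x)$ is an invariant finitely additive probability measure on $\cA$ that depends only on the orbit. Invariance gives $\sum_nm(Q_n)\le1/2$. Choose $n_1<n_2<\cdots$, each as small as possible, with $\sum_{n\ge n_i}m(Q_n)\le2^{-i-2}|F_i|^{-2}$. Put $P_i=\bigcup_{n_i\le n<n_{i+1}}Q_n$, and let $B$ agree on $Gx$ with $\bigcup_{i\ge1}(R_i\cap F_iP_i)$. On $Gx$ we then have $P_i\subseteq\rho^{-1}(C_i)\subseteq F_i^2P_i$. Therefore
\[
\sum_i\ol d(C_i,\rho(x))\le\sum_i|F_i|^2m(P_i)\le\frac14,
\qquad
\ol d\Big(\bigcup_iC_i,\rho(x)\Big)\ge m\Big(X\setminus\bigcup_{n<n_1}Q_n\Big)\ge\frac12.
\]
So again $\rho(x)\in Z$.

\smallskip
\noindent\emph{Step 2.} The set $Z\cap R'$ is syndetic in $Z$. So the restriction of the orbit equivalence relation to it has no invariant probability measure, as such a measure would extend to a finite invariant measure on $Z$. Nadkarni's theorem gives Borel injections $z\mapsto\gamma_n(z)z$ of $Z\cap R'$ into itself with disjoint ranges, where $\gamma_n(z)\in G$ is Borel in $z$. Their lifts $\theta_n(x)=\gamma_n(\rho(x))x$ are injections of $\pi^{-1}(R')$ into itself with disjoint ranges.

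Let $A_0,A_1,\dots$ be Borel sets that separate the points of $X$. Define $\psi(\theta_n(x))=1_{A_n}(x)$, and let $\psi=1_B$ on the rest of $\pi^{-1}(R)$. Suppose that $\pi(x)=\pi(x')$ and that $\psi$ does not $G$-separate $x$ and $x'$. Then $\rho(x)=\rho(x')$. After translating both points, we may assume that they lie in $R'$. With $g=\gamma_n(\rho(x))$, we get $1_{A_n}(x)=\psi(gx)=\psi(gx')=1_{A_n}(x')$. This holds for all $n$, so $x=x'$.
\end{proof}

\subsection{Invariant measures of small entropy}

In this subsection $G\acts X$ is aperiodic, it has an invariant probability measure, and every ergodic one has finite Rokhlin entropy. The Farrell--Varadarajan theorem (see \cite[Lemma 3.2]{AS21}) gives an invariant Borel map $x\mapsto\mu_x$ to the ergodic invariant probability measures such that $\mu\{x:\mu_x=\mu\}=1$ for each ergodic $\mu$. It also shows that every invariant probability measure is an average of ergodic ones.

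Write $\sigma_G(\alpha)$ for the invariant $\sigma$-algebra generated by a partition $\alpha$. For an ergodic $\mu$ and an invariant $\sigma$-algebra $\cF$, the relative Rokhlin entropy $\rh(\mu\mid\cF)$ is the infimum of $\sH_\mu(\alpha\mid\cF)$ over countable partitions $\alpha$ such that $\sigma_G(\alpha)\vee\cF$ contains all Borel sets modulo null sets. We use two consequences of Seward's theorem \cite{Se19}; see \cite[Corollaries 1.4 and 1.5]{AS21}.
\begin{enumerate}
\item[(R1)] The infimum is unchanged if $\sH_\mu(\alpha\mid\cF)$ is replaced by $\sH_\mu(\alpha)$.
\item[(R2)] $\rh(\mu\mid\cF)\le\sH_\mu(\gamma\mid\cF)+\rh(\mu\mid\cF\vee\sigma_G(\gamma))$ for every countable partition $\gamma$.
\end{enumerate}

Fix a refining sequence of finite Borel partitions $\alpha_n$ that separates points. Let $\cA$ be the countable algebra that they generate. Below, $\beta$ and $\gamma$ range over the countably many finite partitions into members of $\cA$. Put $h_\mu(\beta)=\rh(\mu\mid\sigma_G(\beta))$. The Borelness of Rokhlin entropy is due to Alpeev and Seward \cite{AS21}; we prove the case that we need.

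\begin{lemma}\label{lem:borel}
For every ergodic $\mu$, every $\beta$ and $n$, and every $\eta>0$, there is $\gamma$ with
\[
\sH_\mu(\gamma)<h_\mu(\beta)+\eta,\qquad h_\mu(\beta\vee\gamma)<\eta,\qquad\sH_\mu(\alpha_n\mid\sigma_G(\beta\vee\gamma))<\eta.
\]
Moreover, $\mu\mapsto h_\mu(\beta)$ is Borel. In particular, $\mu\mapsto\rh(\mu)$ is Borel.
\end{lemma}

\begin{proof}
By (R1) there is a countable partition $\xi$ with $\sH_\mu(\xi)<h_\mu(\beta)+\eta$ such that $\beta\vee\xi$ is generating. Choose a finite $F\subseteq G$ with $\sH_\mu(\alpha_n\mid\bigvee_{g\in F}g(\beta\vee\xi))<\eta/2$. For any $\gamma$, the three quantities in the lemma are at most
\[
\sH_\mu(\xi)+\sH_\mu(\gamma\mid\xi),\qquad\sH_\mu(\xi\mid\gamma),\qquad\eta/2+|F|\,\sH_\mu(\xi\mid\gamma),
\]
respectively. Since $\xi$ has finite entropy, we can make $\sH_\mu(\gamma\mid\xi)+\sH_\mu(\xi\mid\gamma)$ as small as we like. This proves the first assertion. We claim that
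\[
h_\mu(\beta)=\sup_n\inf_\gamma\big(\sH_\mu(\gamma)+\sH_\mu(\alpha_n\mid\sigma_G(\beta\vee\gamma))\big).
\]
The inequality $\ge$ has just been shown. For $\le$, apply (R2) to $\gamma$ and then to $\alpha_n$, and note that $h_\mu(\beta\vee\gamma\vee\alpha_n)\le\sH_\mu(\xi\mid\alpha_n)\to0$. The right side is a Borel function of $\mu$.
\end{proof}

The next proof stores variable-length code words by a greedy matching. This adapts a technique of Seward \cite{Se15,Se19}, and we carry it out for all measures at once.

\begin{proposition}\label{prop:code}
Let $\pi:X\to Y$ be an equivariant Borel map to a uniformly aperiodic action, let $R\subseteq Y$ be Borel, and let $\epsilon>0$. Suppose that $\rh(\mu)+\epsilon<\mu(R)\log k$ for every ergodic $\mu$ on $X$. Then there are an invariant Borel set $X'\subseteq X$, conull for every ergodic $\mu$, and a Borel coloring $\psi:X'\cap R\to k$ that $G$-separates all distinct $x,x'\in X'$ with $\pi(x)=\pi(x')$ and $\mu_x=\mu_{x'}$.
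\end{proposition}

\begin{proof}
Fix $\eta>0$ with $\eta(1+2\log k)<\epsilon$. We will obtain $X'$ by discarding three invariant Borel sets, each null for every ergodic measure.

For ergodic $\mu$, let $\beta_0^\mu$ be the trivial partition. Let $\beta_n^\mu=\beta_{n-1}^\mu\vee\gamma$, where $\gamma$ is the first partition that satisfies Lemma \ref{lem:borel} for $\beta^\mu_{n-1}$, $n$, and $2^{-n-1}\eta$. These partitions depend on $\mu$ in a Borel way. Together they generate modulo $\mu$, and $\sH_\mu(\beta_n^\mu)\le\rh(\mu)+\eta$ for all $n$. Let $\xi(x)\in\N^\N$ list the indices of the pieces of $\beta_1^{\mu_x},\beta_2^{\mu_x},\dots$ that contain $x$, and put
\[
I(x)=-\log\mu_x\{y:\xi(y)=\xi(x)\}.
\]
By monotone convergence, $\int I\,d\mu\le\rh(\mu)+\eta$. Discard the orbits on which $I$ takes the value $\infty$.

For $A\in\cA$, consider the $\mu_x$-conditional probability of $A$ given the piece of $\bigvee_{g\in S_n}g\beta_n^{\mu_x}$ that contains $x$. By the martingale theorem it tends to $1_A(x)$ almost everywhere for every ergodic measure. Discard the orbits on which this fails somewhere for some $A$. Each remaining point $x$ is determined by $\mu_x$ and $(\xi(gx))_{g\in G}$.

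By Lemma \ref{lem:synd}, choose a syndetic Borel set $C\subseteq Y$ of measure at most $\eta$ for all invariant probability measures. Fix a finite ordered set $F\subseteq G$ with $Y=FC$. For $c\in\pi^{-1}(C)$, let $F_c$ consist of those $g\in F$ such that $g$ is the first $g'\in F$ with $gc\in g'C$. Then $F_c$ depends only on $\pi(c)$, and every point of $X$ is uniquely of the form $gc$ with $c\in C$ and $g\in F_c$.

For an ergodic $\mu$ and $r\in\N$, order $(\N^\N)^r$ lexicographically and let $P=(\xi_*\mu)^r$. The intervals $[P\{v:v<u\},P\{v:v\le u\})$, for atoms $u$ of $P$, are disjoint. Code $u$ by the first shortest nonempty word over $k$ whose $k$-adic interval lies inside the interval of $u$. This code is prefix-free and depends on $\mu$ in a Borel way. The word for $u$ has length at most $2-\log_kP\{u\}$.

Assign to $c\in\pi^{-1}(C)$ the word for $(\xi(gc))_{g\in F_c}$ in the code for $\mu_c$ and $|F_c|$. Let $C_i$ be the set of $c$ whose word has length at least $i$. For every ergodic $\mu$,
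\begin{equation}\label{eq:length}
\sum_{i\ge1}\mu(C_i)\le2\mu(C)+\frac1{\log k}\int I\,d\mu<\mu(R).
\end{equation}

Enumerate $G$ as $g_0,g_1,\dots$. For $i=1,2,\dots$ in turn, do the following for $j=0,1,\dots$ in turn. Each $c\in C_i$ that has not yet stored its $i$th letter stores it as $\psi(g_jc)$, provided that $g_jc$ lies in $R$ and is still uncolored. At the end, give color $0$ to the unused points of $R$.

If some letter is never stored, then every point of $R$ in that orbit has been used. For an ergodic $\mu$, the set of such orbits is null or conull. It is not conull, since by (\ref{eq:length}) the used points have measure less than $\mu(R)$. Discard these orbits. This defines $X'$.

Let $x,x'\in X'$ have the same image under $\pi$ and the same measure, and suppose that $\psi$ does not $G$-separate them. We show by induction on $i$ that for all $g$, we have $gx\in C_i$ if and only if $gx'\in C_i$, and in that case these points use the same $g_j$ to store the same $i$th letter. Since the code is prefix-free, membership in $C_i$ is determined by the first $i-1$ letters. So stage $i$ of the procedure runs identically along the two orbits, and the stored letters agree because $x$ and $x'$ are not separated. It follows that $\xi(gx)=\xi(gx')$ for all $g$, and hence $x=x'$.
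\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:inj}]
(b)$\Rightarrow$(a). Choose $\epsilon>0$ with $\sup_\mu\rh(\mu)+\epsilon<(1-2\epsilon)\log k$. Take $Y$, $\pi$, $R$, and $\phi$ from Lemma \ref{lem:room}. By Lemma \ref{lem:synd}, choose disjoint syndetic Borel sets $R^*,R_0,R_1,\ldots\subseteq R$ whose union has measure at most $\epsilon$ for all invariant probability measures. Let $R^{**}$ be the rest of $R$, so $\mu(R^{**})\ge1-2\epsilon$ for every invariant $\mu$ on $X$.

Apply Proposition \ref{prop:code} to $R^{**}$ to get a set $X'$ and a coloring of $X'\cap R^{**}$. If $X$ has no invariant probability measure, take $X'=\varnothing$ instead. In either case $X\setminus X'$ has no invariant probability measure, so Proposition \ref{prop:null} gives a coloring of $R^*\setminus X'$. Fix an invariant Borel map $b:X\to2^\N$ such that $b(x)$ determines whether $x\in X'$ and, if so, determines $\mu_x$. Give each $x\in R_n$ the color $b(x)(n)$. Let $\psi:X\to k$ be the union of $\phi$ and these colorings, extended by $0$.

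Since $\pi=\Phi\circ\wh\psi$ with $\Phi$ continuous, $\wh\psi$ is uniformly class-bijective. Suppose that $\wh\psi(x)=\wh\psi(x')$. Then $\pi(x)=\pi(x')$. Reading the colors on the sets $R_n$ gives $b(x)=b(x')$. Now Proposition \ref{prop:code} or Proposition \ref{prop:null} gives $x=x'$.

\smallskip
(a)$\Rightarrow$(b). Let $\wh\psi$ be as in (a), and take the window $V$ from Remark \ref{rem:nonconst}. Fix an ergodic $\mu$ and $\eta>0$. By Theorem \ref{thm:main}.(4) there is a partition $\gamma=\{A,X\setminus A\}$ with $\sH_\mu(\gamma)<\eta$ and $f_A$ class-bijective. Put $\cF=\sigma_G(\gamma)$, and let $C$ be the preimage under $f_A$ of a $V^2$-net of $2^G$. The sets $Vc$, $c\in C$, are disjoint, and $\mu(C)\ge|V|^{-2}$.

Let $\zeta$ be the finite partition that records $(\psi(vc))_{v\in V}$ at points $c\in C$, records nothing on $VC\setminus C$, and records $\psi(x)$ at points $x\notin VC$. Then $\psi$ is measurable for $\sigma_G(\zeta)\vee\cF$, so this $\sigma$-algebra contains all Borel sets. The point $f_A(c)$ determines which of the points $vc$ coincide. So, given $f_A(c)$, there are at most $k^{|Vc|}-1$ possibilities for $\zeta$ at $c$. Since $\int_C|Vc|\,d\mu(c)=\mu(VC)$, we get
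\begin{align*}
\sH_\mu(\zeta\mid\cF)&\le\mu(X\setminus VC)\log k+\int_C\log(k^{|Vc|}-1)\,d\mu(c)\\
&\le\log k+|V|^{-2}\log(1-k^{-|V|}).
\end{align*}
By (R2), $\rh(\mu)\le\eta+\sH_\mu(\zeta\mid\cF)$. Letting $\eta\to0$ gives a bound that is less than $\log k$ and independent of $\mu$.
\end{proof}

\begin{remark}\label{rem:ones}
By Lemma \ref{lem:room}.(ii), for any finite $V_0\subseteq G$ the embedding $\wh\psi$ in (a) can be chosen so that every orbit contains a point $x$ with $\psi=1$ on $V_0x$.
\end{remark}

\end{document}
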